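\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\G}{\mathbb G}
\newcommand{\A}{\mathbb A}
\newcommand{\g}{\mathfrak g}
\newcommand{\e}{\mathbf e}
\newcommand{\n}{\mathbf n}
\newcommand{\eps}{\epsilon}
\newcommand{\RR}{\mathcal R}
\newcommand{\tp}{\widetilde\pi}
\newcommand{\tv}{\widetilde v}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Polynomial differences in nilpotent groups]{Differences along polynomial sequences in discrete nilpotent groups: quantitative Furstenberg--S\'ark\"ozy theorems}
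\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a quantitative Furstenberg--S\'ark\"ozy theorem for polynomial sequences $g$ in discrete nilpotent groups of arbitrary step. A subset of a ball of radius $R$ that contains no pair $x$, $g(n)x$ has density $O(\exp(-(\log R)^c))$, and it has density $O(R^{-c})$ if $g(-n)=g(n)^{-1}$. Both bounds follow from an inequality for positive definite functions. We also show that this inequality cannot hold with a power saving for every $g$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

Recurrence along polynomial sequences raises several quantitative questions. Let $\G$ be a finitely generated, torsion-free nilpotent group and let $g:\Z\to\G$ be a polynomial sequence with $g(0)=1$ (Definition \ref{def} below). We consider three of these questions.
\medskip

{\bf Problem 1.} (Difference-free sets) Let $B_R$ be the ball of radius $R$ about the identity in a word metric on $\G$. How large can a set $A\subseteq B_R$ be if
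\[
g(n)x\notin A\qquad\text{for all }x\in A\text{ and }n\geq1?
\]

{\bf Problem 2.} (Return times) Let $\G$ act on a probability space $(\Omega,\mathbb P)$, preserving the measure, and let $E\subseteq\Omega$. How large must $N$ be, in terms of $\mathbb P(E)$, to ensure that
\[
\mathbb P(E\cap g(n)E)>0\qquad\text{for some }1\leq n\leq N?
\]

{\bf Problem 3.} (The van der Corput property) Let $\pi$ be a unitary representation of $\G$, let $v$ be a unit vector, and let $v_0$ be its projection on the invariant vectors. How large can $\|v_0\|$ be if
\[
\re\langle\pi(g(n))v,v\rangle=0\qquad\text{for all }1\leq n\leq N?
\]

A bound in Problem 3 gives one in Problem 2, and this in turn gives one in Problem 1.

For $\G=\Z$ and $g(n)=n^2$, Problem 1 goes back to Furstenberg \cite{Fu} and S\'ark\"ozy \cite{Sa}. After a long series of improvements, see \cite{BM}, Green and Sawhney \cite{GS} obtained the density bound $\exp(-c\sqrt{\log R})$, and their method was extended to intersective polynomials in \cite{AAC}. We claim nothing new about Problem 1 in $\Z$. For the moment curve in $\Z^k$, a bound of logarithmic type is due to Lyall and Magyar \cite{LM}.

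Problem 3 originates in the work of Kamae and Mend\`es France \cite{KM}, and the question of rates is discussed in \cite[Chapter 2]{Mo}. Green \cite{Gr} proved a power saving for the shifted primes. For polynomials, the best bounds that we know of are negative powers of $\log N$, even in $\Z$: see Slijep\v cevi\'c \cite{Sl} for the squares and Nin\v cevi\'c and Slijep\v cevi\'c \cite{NS} for odd polynomials.

Much less is known when $\G$ is not commutative. Leibman's multiple recurrence theorem \cite{Le} answers Problems 1 and 2 qualitatively, and popular difference theorems in step $2$ were recently proved in \cite{KKS}. These results give no rate. We are not aware of any published rate for general sequences in a non-commutative group, including the Heisenberg group. In this paper we obtain rates in all three problems, in every step.

\begin{definition}\label{def}
A polynomial sequence in $\G$ is a map of the form $g(n)=\gamma_1^{p_1(n)}\cdots\gamma_k^{p_k(n)}$, where $\gamma_i\in\G$, $p_i\in\Z[n]$ and $p_i(0)=0$. It is odd if $g(-n)=g(n)^{-1}$ for all $n$. Given $c>0$ we write
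\[
\varepsilon(N)=\begin{cases}N^{-c}&\text{if }g\text{ is odd},\\ \exp(-(\log N)^c)&\text{otherwise}.\end{cases}
\]
\end{definition}

For example, $n\mapsto a^nb^{n^3}a^n$ is odd for any $a,b\in\G$. Our main result is the following.

\begin{theorem}\label{Main1}
Let $g$ be a polynomial sequence in a finitely generated, torsion-free nilpotent group $\G$. There are $C,c>0$, depending only on $\G$ and $g$, such that for every unitary representation $\pi$ of $\G$, every unit vector $v$ and every integer $N\geq2$,
\begin{equation}\label{main}
\|v_0\|^2\leq C\varepsilon(N)+C\max_{1\leq n\leq N}\big|\re\langle\pi(g(n))v,v\rangle\big|^c.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
For suitable $C,c>0$, depending on $\G$, $g$ and the word metric, the following hold.

(i) In Problem 2, if $\mathbb P(E)\geq C\varepsilon(N)$, then $\mathbb P(E\cap g(n)E)\geq C^{-1}\mathbb P(E)^C$ for some $1\leq n\leq N$.

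(ii) In Problem 1, $|A|\leq C\varepsilon(R)|B_R|$ for all $R\geq2$.
\end{corollary}

The stretched exponential bound also holds when $\G$ has torsion, since $g$ lifts to a free nilpotent group. The distinction between the two cases in Theorem \ref{Main1} cannot be removed.

\begin{proposition}\label{lower}
For every large $N$ there are a unitary representation $\pi$ of $\Z$ and a unit vector $v$ such that $\langle\pi(n^2)v,v\rangle=0$ for $1\leq n\leq N$ and
\[
\|v_0\|^2\geq\exp\big(-C\sqrt{\log N}\log\log N\big).
\]
\end{proposition}

Thus in Problem 3 the cubes admit a power saving and the squares do not, and the general bound \eqref{main} is optimal apart from the values of $C$ and $c$. We do not know whether Corollary \ref{cor} holds with a power saving for all $g$.

Let us outline the proof. We avoid the Fourier transform on $\G$ by using the idea of Ionescu, Magyar and Wainger \cite{IMW}: to study an average $T$ along $g$, one computes the kernel of $(T^\ast T)^r$ for large $r$, which is much more regular, and then returns to $T$. This computation rests on an exponential sum estimate that they proved in step $2$. It was used in \cite{IMMS1,IMMS2} for ergodic theorems and a Waring formula, and its extension to higher step is singled out as a problem in \cite{IMMS1}. We prove such an estimate in every step (Proposition \ref{minarcs}) by taking powers twice. A fixed power makes Weyl differencing detect every commutator and gives a small saving in operator norm. A large power turns this into a large saving for the sums.

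The formula for the kernel allows us to replace $\G$ by the product of a Lie group and finite $p$-groups. There the average $T_q$ along $g(qn)$ factors over the primes. This passage is modelled on the adelic treatment of major arcs in the commutative case \cite{Ta}. We then consider, roughly, the Euler product
\[
\mathcal H(z)=\zeta(z)^{-1}\sum_q q^{-z}T_q.
\]
On the line $\re z=2$ only small $q$ matter, so the hypothesis of Problem 3 makes $\re\langle T_qv,v\rangle$ small for all the relevant terms. At a small real point $z_0$ every Euler factor is almost positive (Lemma \ref{pos}), so $\re\langle\mathcal H(z_0)v,v\rangle$ is essentially at least $\|v_0\|^2$. The operator $\mathcal H(z_0)$ involves enormous values of $q$, about which the hypothesis says nothing, and we connect the two estimates by the three lines theorem. If $g$ is odd, the Euler factors are positive. In general they have small skew parts, and the accumulation of these accounts for the weaker bound.

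Averaging over moduli to gain positivity goes back to \cite{KM}. Positive operators built one prime at a time were used by Matolcsi and Ruzsa \cite{MR} for cubic residues, and Euler products of weights appear in \cite{Gr}. The descent through the weights in section \ref{oscil} follows \cite{IMW}.

In section \ref{transference} we reduce to a graded model and deduce Corollary \ref{cor}. Section \ref{kernels} describes the kernels of high powers and passes to the product group. Section \ref{proofthm} proves the theorem in the model. The exponential sum estimates and the positivity lemma used there are proved in sections \ref{oscil} and \ref{orthog}, and Proposition \ref{lower} is proved in section \ref{example}.

\section{Transference to a graded model}\label{transference}

A \emph{graded model} consists of the following data. First, $\g=\R^m$ is a graded nilpotent Lie algebra whose standard basis vectors are homogeneous, of weights $w_1,\ldots,w_m\in\{1,\ldots,\ell\}$, and whose Baker--Campbell--Hausdorff product is given by polynomials with integer coefficients. Second, $X_1,\ldots,X_d\in\Z^m$ generate $\g$, and $X_j$ is either zero or homogeneous of weight $j$.

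We write $G$ for $\R^m$ with this product, so that $x^{-1}=-x$ and Lebesgue measure is a Haar measure. We put
\[
\Gamma=\Z^m,\quad g_0(t)=\sum_{j=1}^dt^jX_j,\quad \lambda\circ x=(\lambda^{w_i}x_i)_{i},\quad\Theta=\sum_{i=1}^mw_i.
\]
The component of $x$ of weight $w$ is denoted $x^{(w)}$, and $|x|=\max|x_i|$. Reduction modulo $M$ maps $\Gamma$ onto a group $\Gamma_M$ with underlying set $(\Z/M\Z)^m$. Dilations by integers are endomorphisms of $\Gamma$ and $\Gamma_M$, and $g_0(\lambda t)=\lambda\circ g_0(t)$. The curve $g_0^{-1}$ also comes from a graded model, with generators $-X_j$.

\begin{lemma}\label{morphism}
If $g$ is not identically $1$, there are a graded model, an integer $b\geq1$ and a homomorphism $\iota:\Gamma\to\G$ with $\iota(g_0(n))=g(bn)$. If $g$ is odd, so is $g_0$.
\end{lemma}

\begin{proof}
By Malcev's theory \cite[Chapter 5]{CG}, $\G$ is a lattice in a simply connected nilpotent Lie group, $\log\G$ spans a nilpotent Lie algebra $\mathfrak h$ over $\Q$, and $\log\G$ contains a full additive lattice $\Lambda$ of $\mathfrak h$. We have $\log g(n)=\sum_{j=1}^dn^jY_j$ with $Y_j\in\mathfrak h$. If $g$ is odd, then $Y_j=0$ for even $j$.

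Consider the subalgebra of $\mathfrak h\otimes\Q[u]$ generated by the elements $Y_ju^j$. It is finite dimensional, nilpotent, and graded by the powers of $u$. Choose a homogeneous basis and multiply it by a sufficiently divisible integer. Then the product has integer coefficients in this basis, and the substitution $u=1$ maps the basis into $\Lambda$. Let $\iota$ be this substitution followed by $\exp$. Finally choose $b$ so that all $X_j=b^jY_ju^j$ have integer coordinates.
\end{proof}

If we replace $\pi$ by $\pi\circ\iota$, the norm of $v_0$ can only increase. So Theorem \ref{Main1}, which is trivial for $g\equiv1$, follows from the next statement applied with $\lfloor N/b\rfloor$ in place of $N$.

\begin{theorem}\label{Main2}
In every graded model, \eqref{main} holds for the group $\Gamma$, the sequence $g_0$ and all sufficiently large $N$.
\end{theorem}

\begin{proof}[Proof of Corollary \ref{cor}]
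For (i), apply Theorem \ref{Main1} to $v=\mathbb P(E)^{-1/2}\mathbf 1_E\in L^2(\Omega)$, for which $\|v_0\|^2\geq\mathbb P(E)$.

For (ii), we may assume that $A\neq\emptyset$ and that $R$ is large. The word length of $g(n)$ grows polynomially, so there is $N\geq R^{c}$ with $g(n)\in B_R$ for $1\leq n\leq N$. The set $\Sigma=A^{-1}B_RA$ is symmetric and contains $1$. Let $\Omega=[0,1]^{\G}$ with the product measure and the action $(\gamma\omega)_y=\omega_{y\gamma}$. Call $y$ a center of $\omega$ if $\omega_y<\omega_{y'}$ for all $y'\in\Sigma y\setminus\{y\}$. This has probability $1/|\Sigma|$, and distinct centers $y,y'$ satisfy $y'y^{-1}\notin\Sigma$.

Let $A(\omega)$ be the union of the sets $Ay$ over all centers $y$. The union is disjoint, so $E=\{\omega:1\in A(\omega)\}$ has probability $|A|/|\Sigma|$. Moreover $\gamma\omega\in E$ if and only if $\gamma\in A(\omega)$. If $1=ay$ and $g(n)=a'y'$, with $a,a'\in A$, centers $y,y'$ and $1\leq n\leq N$, then $y'y^{-1}=a'^{-1}g(n)a\in\Sigma$. Hence $y=y'$ and $a'=g(n)a$, which is excluded. So $\mathbb P(E\cap g(n)E)=0$ for $1\le n\leq N$, and (i) gives $|A|\leq C\varepsilon(N)|B_{3R}|$. Finally $|B_{3R}|\lesssim|B_R|$, because $|B_R|$ is comparable to a power of $R$ \cite{Ba}.
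\end{proof}

From now on we fix a graded model and write $g$ for $g_0$. Implied constants may depend on the model, but never on a representation.

\section{The main kernels and the product group}\label{kernels}

We write $\e(t)=e^{2\pi it}$ and $\rho(\nu)=\int\rho\,d\nu$. Finite groups carry their normalized Haar measure. The symbol $T^\#$ stands for either $T$ or $T^\ast$, chosen independently at each occurrence. For $\n=(n_1,\ldots,n_{2r})\in\R^{2r}$ let
\begin{equation}\label{D}
D(\n)=g(n_1)^{-1}g(n_2)\cdots g(n_{2r-1})^{-1}g(n_{2r}).
\end{equation}
Then $D^{(w)}$ is a homogeneous polynomial of degree $w$ with integer coefficients. If $T$ is an average of the operators $\rho(g(n))$, then $(T^\ast T)^r$ is the corresponding average of the operators $\rho(D(\n))$. As in \cite{IMW}, we return from this power to $T$ by the inequality
\begin{equation}\label{TT}
\|TB\|^{2r}\leq\|B\|^{2r-1}\|(T^\ast T)^rB\|,\qquad r\text{ a power of }2,
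\end{equation}
which follows by iterating $\|TB\|^2\leq\|B\|\,\|T^\ast TB\|$.

Let $\eps_0=1/(4m+8)$. We fix a power of two $r$ for which Proposition \ref{minarcs} holds for both $g$ and $g^{-1}$, and we put $\beta=1/(2r)$.

\begin{proposition}\label{majarcs}
(a) There are functions $\mathfrak S_q$ on $\Gamma$, of period $q$ in each coordinate and with $|\mathfrak S_q|\lesssim q^{-2}$, such that for every $M$ the law of $D(\n)$ in $\Gamma_M$, for $\n$ uniform modulo $M$, has density $\sum_{q\mid M}\mathfrak S_q$.

(b) The law of $D(\n)$ in $G$, for $\n$ uniform in $[0,1]^{2r}$, has a compactly supported $C^1$ density $\mathfrak J$.

(c) The law $\kappa_N$ of $D(\n)$ in $\Gamma$, for $\n$ uniform in $\{1,\ldots,N\}^{2r}$, satisfies
\[
\kappa_N(x)=N^{-\Theta}\Big[\mathfrak J(N^{-1}\circ x)\sum_{q\geq1}\mathfrak S_q(x)+O(N^{-\eps_0})\Big]
\]
uniformly in $x$.
\end{proposition}

\begin{proof}
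In the notation of section \ref{oscil}, let
\[
\mathfrak S_q(x)=\sum_{a}S(a/q)\e(-a\cdot x/q),\qquad\mathfrak J(x)=\int_{\R^m}J(\xi)\e(-\xi\cdot x)\,d\xi,
\]
where $a/q$ runs over the points of $(\Q/\Z)^m$ of exact denominator $q$. Parts (a) and (b) follow from Proposition \ref{minarcs}(iii) and Fourier inversion.

For (c), write $\kappa_N(x)=\int_{(\R/\Z)^m}S_N(\theta)\e(-\theta\cdot x)\,d\theta$ and let $H=N^{\eps_0}$. By Proposition \ref{minarcs}(i), the complement of $\mathfrak M_N$ contributes $O(N^{-\Theta-1})$. For large $N$ the arcs forming $\mathfrak M_N$ are disjoint, and their total measure is $O(H^{2m+1}N^{-\Theta})$. On them we replace $S_N$ by $S(a/q)J(\xi)$, at a total cost of $O(H^{2m+3}N^{-1-\Theta})$. Completing the sum over $q\leq H$ and the integral over $|\xi|\leq H$ costs $O(H^{-1}N^{-\Theta})$.
\end{proof}

Let $\mu_t$ be the law of $g(u)\in G$ for $u$ uniform in $[0,t]$. Let $\sigma_{q,M}$ be the law of $g(qn)\in\Gamma_M$ for $n$ uniform modulo $M$. The next lemma says that an average at a fine scale acts almost as the identity next to an average at a coarser scale.

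\begin{lemma}\label{local}
(a) If $\rho$ is a unitary representation of $G$ and $0<t'\leq t$, then
\[
\|\rho(\mu_t)^\#(I-\rho(\mu_{t'})^\#)\|\lesssim(t'/t)^\beta.
\]

(b) If $\rho$ is a unitary representation of $\Gamma_M$ and $h,h'\geq1$ are integers, then
\[
\|\rho(\sigma_{h',M})^\#(I-\rho(\sigma_{hh',M})^\#)\|\lesssim\Big(\sum_{q\mid M,\ q\nmid h}q^{-2}\Big)^\beta.
\]

(c) If $M$ is a power of a prime $p$, then $\rho(\sigma_{1,M})$ has norm $O(p^{-\beta})$ on the orthogonal complement of the invariant vectors.
\end{lemma}

\begin{proof}
After composing $\rho$ with a dilation we may assume $t=1$ and $h'=1$. Since Proposition \ref{majarcs} also applies to $g^{-1}$, we may drop the first $\#$.

For (a), let $y=g(u)^{\pm1}$ with $0\leq u\leq t'$. Then $\|\mathfrak J-\mathfrak J\ast\delta_y\|_{L^1}\lesssim t'$. Apply \eqref{TT} with $T=\rho(\mu_1)$ and $B=I-\rho(y)$, and average over $u$.

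For (b), let $E$ be the projection on the vectors fixed by the image in $\Gamma_M$ of the normal subgroup $h\Z^m$. If $q\mid M$ and $q\mid h$, then $\rho(\mathfrak S_q)(I-E)=0$. By \eqref{TT} and Proposition \ref{majarcs}(a),
\[
\|\rho(\sigma_{1,M})(I-E)\|^{2r}\lesssim\sum_{q\mid M,\ q\nmid h}q^{-2}.
\]
This gives (c) when $h=1$. It gives (b) because $g(hn)\in h\Z^m$, so that $E(I-\rho(\sigma_{h,M})^\#)=0$.
\end{proof}

We now separate the real and arithmetic parts of an average over the integers.

\begin{proposition}\label{product}
There is $\eps>0$ with the following property. Let $N$ be large, let $\pi$ be a unitary representation of $\Gamma$, and let $v$ be a unit vector. Then there are an integer $M$, a unitary representation $\tp$ of $G\times\Gamma_M$ and a vector $\tv$, with $\|\tv\|^2\leq3$ and $\|\tv_0\|\geq\|v_0\|$, such that
\begin{equation}\label{prod1}
\langle\tp(\mu_t\otimes\sigma_{q,M})\tv,\tv\rangle=\frac1{\lfloor t/q\rfloor}\sum_{1\leq n\leq t/q}\langle\pi(g(qn))v,v\rangle+O(N^{-\beta\eps})
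\end{equation}
for all integers $1\leq q\leq N^\eps$ and all $t\in[N^{1-\eps},N]$.
\end{proposition}

\begin{proof}
Put $Y=N^\eps$, $Q=\lfloor Y^{\ell+1}\rfloor$, $M=Q!$ and $\A=G\times\Gamma_M$. We embed $\Gamma$ diagonally in $\A$, where it is a lattice of covolume $1$. For $K\in C_c(\A)$ let $K^\ast(y)=\overline{K(y^{-1})}$ and
\[
\RR(K)=\sum_{\gamma\in\Gamma}K(\gamma)\pi(\gamma).
\]

{\bf Step 1.} We define $\tp$ and $\tv$. Let $\tp$ be the induced representation. It acts by left translation on the functions $F$ on $\A$ that satisfy $F(y\gamma)=\pi(\gamma)^{-1}F(y)$ and are square integrable on $\A/\Gamma$. For $K\in C_c(\A)$ put $v_K(y)=\sum_\gamma K(y\gamma)\pi(\gamma)v$. Then $\tp(\nu)v_K=v_{\nu\ast K}$, and unfolding the integral gives
\begin{equation}\label{unfold}
\langle v_K,v_{K'}\rangle=\langle\RR(K'^\ast\ast K)v,v\rangle.
\end{equation}
This holds for every $v$, so $\RR(K^\ast\ast K)\geq0$.

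For $h\mid M$ let $\psi_h(x)=\sum_a\e(a\cdot x/h)$, summed over the $a/h$ of exact denominator $h$. The function $\chi_h=\sum_{h'\mid h}\psi_{h'}$ is the normalized indicator of the kernel of $\Gamma_M\to\Gamma_h$. Convolution with $\chi_h$, on either side, averages over residue classes modulo $h$. By M\"obius inversion, convolution with $\psi_h$ on $\Gamma_M$ is the same as additive convolution. Hence the $\psi_h$ are mutually orthogonal self-adjoint idempotents, and convolution with $\psi=\sum_{h\leq Q}\psi_h$ fixes every function of period at most $Q$.

Fix a smooth even function $\varphi\geq0$ on $G$, with compact support and integral $1$. Let
\[
\Phi(x)=(Y^2/N)^{\Theta}\varphi((Y^2/N)\circ x),\qquad\Psi=\Phi\otimes\psi,\qquad\tv=v_\Psi.
\]
Then $\Psi=\Psi^\ast$ and $\int\Psi=1$. The constant function $v_0$ is $\tp$-invariant, has norm $\|v_0\|$, and has inner product $\|v_0\|^2$ with $\tv$. Thus $\|\tv_0\|\geq\|v_0\|$.
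\medskip

{\bf Step 2.} We show that $\RR$ is almost multiplicative. Call $K$ \emph{admissible} if it is a sum of $Y^{O(1)}$ functions
\[
(x,k)\mapsto N^{-\Theta}F(N^{-1}\circ x)f(k),
\]
where $F$ is supported in a fixed compact set, $\|F\|_{C^1}+\|f\|_\infty\lesssim Y^{O(1)}$, and $f$ has period at most $Q$. The exponents $O(1)$ are independent of $\eps$.

Fix $q$ and $t$ as in the statement. Let $N'=\lfloor t/q\rfloor$, $\nu=\mu_t\otimes\sigma_{q,M}$ and $T=\frac1{N'}\sum_{n=1}^{N'}\pi(g(qn))$. For admissible $K,K'$ we claim that
\begin{equation}\label{mult}
\|\RR(K)\RR(K')-\RR(K\ast K')\|+\|T\RR(K)-\RR(\nu\ast K)\|\lesssim Y^{O(1)}/N.
\end{equation}
It suffices to treat single terms. The kernel of $\RR(K)\RR(K')$ at $x\in\Gamma$ is
\[
N^{-2\Theta}\sum_{y\in\Gamma}F(N^{-1}\circ y)F'(N^{-1}\circ(y^{-1}x))f(y)f'(y^{-1}x).
\]
Split $y$ into classes modulo a common period of $f$ and $f'$, which may be taken at most $Q^2$, and compare each Riemann sum with its integral. The result is $(K\ast K')(x)+O(Y^{O(1)}N^{-\Theta-1})$. Only $O(N^\Theta)$ points $x$ contribute, so the error has $\ell^1$ norm $O(Y^{O(1)}/N)$. The second estimate is proved in the same way, by splitting $n$ into classes modulo the period of $f$.

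We take $\eps$ so small that all errors $Y^{O(1)}/N$ below, as well as $N'^{-\eps_0}$, are $O(1/Y)$.
\medskip

{\bf Step 3.} We bound $\tv$. For $h\leq Q$ let $\Pi_h=\RR((\Phi\ast\Phi)\otimes\psi_h)$. Apply \eqref{unfold} to $\Phi\otimes\psi_h$ and to $\Phi\otimes(\chi_h-\psi_h)$. This gives
\[
0\leq\Pi_h\leq\RR((\Phi\ast\Phi)\otimes\chi_h)\leq2I,
\]
the last inequality because the kernel is nonnegative and its sum over $\Gamma$ is $1+O(1/Y)$. By \eqref{mult}, $\|\Pi_h\Pi_{h'}\|\lesssim Y^{O(1)}/N$ for $h\neq h'$. So the positive operator $\Pi'=\sum_{h\leq Q}\Pi_h=\RR(\Psi\ast\Psi)$ satisfies $\Pi'^2\leq2\Pi'+O(1/Y)$. Hence $\|\Pi'\|\leq3$, and $\|\tv\|^2\leq3$ by \eqref{unfold}. The self-adjoint operator $\Pi=\RR(\Psi)$ satisfies $\Pi^2=\Pi'+O(1/Y)$, so $\|\Pi\|\leq2$.
\medskip

{\bf Step 4.} By \eqref{unfold} and \eqref{mult}, the left side of \eqref{prod1} is $\langle\Pi T\Pi v,v\rangle+O(1/Y)$. It remains to show that $\|T^\#(I-\Pi)\|\lesssim Y^{-\beta}$. By \eqref{TT} and the symmetry between $g$ and $g^{-1}$, it is enough to prove
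\begin{equation}\label{prod2}
\|(T^\ast T)^r(I-\Pi)\|\lesssim1/Y.
\end{equation}

The kernel of $(T^\ast T)^r$ is the image of $\kappa_{N'}$ under $x\mapsto q\circ x$. Let $t'=qN'$ and $K=\mathfrak J_{t'}\otimes f$, where
\[
\mathfrak J_{t'}(x)=t'^{-\Theta}\mathfrak J(t'^{-1}\circ x),\qquad f(x)=q^\Theta\mathbf 1_{q\circ\Gamma}(x)\sum_{h\leq Y}\mathfrak S_h(q^{-1}\circ x).
\]
Proposition \ref{majarcs} shows that this kernel differs from $K|_\Gamma$ by $O(1/Y)$ in $\ell^1$. The term of $f$ with index $h$ has period $q^\ell h\leq Q$. Therefore $K$ is admissible, $f\ast\psi=f$, and
\[
K\ast\Psi-K=(\mathfrak J_{t'}\ast\Phi-\mathfrak J_{t'})\otimes f.
\]
Since $\mathfrak J$ is $C^1$ and $N/Y^2\lesssim t'/Y$, this function is $O(Y^{-1}t'^{-\Theta}q^\Theta)=O(Y^{-1}N'^{-\Theta})$. It is nonzero at $O(N'^\Theta)$ points of $\Gamma$. So $\|\RR(K\ast\Psi-K)\|\lesssim1/Y$, and \eqref{prod2} follows from \eqref{mult} and $\|\Pi\|\leq2$.
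\end{proof}

\section{Proof of Theorem \ref{Main2}}\label{proofthm}

Let $M,\tp,\tv$ be given by Proposition \ref{product}, and put
\[
\eta=\max_{1\leq n\leq N}|\re\langle\pi(g(n))v,v\rangle|.
\]
Let $P\geq P_0$ be a parameter, where $P_0$ is a large constant. Let $W$ be the product of the primes $p\leq P$, and let $L$ be the largest integer with $W^L\leq N^{\eps/2}$. Let $\mathcal P$ be the set of primes $p>P$ dividing $M$, and write $M=M_0\prod_{p\in\mathcal P}M_p$, where $M_p$ is the full power of $p$ in $M$. Then
\begin{equation}\label{factors}
G\times\Gamma_M=(G\times\Gamma_{M_0})\times\prod_{p\in\mathcal P}\Gamma_{M_p}.
\end{equation}
Operators that come from different factors commute.

For the first factor we define
\[
U_k=\tp(\mu_{2^{-k}N}\otimes\sigma_{W^k,M_0})\quad(0\leq k<L),\qquad U_L=I.
\]
For $p\in\mathcal P$ and $k\geq0$ we define $U_{p,k}=\tp(\sigma_{p^k,M_p})$, which equals $I$ once $p^k\geq M_p$. A divisor of $M_0$ that does not divide $W^i$ is at least $2^{i+1}$. So Lemma \ref{local} gives, for $k\leq j$,
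\[
\|U_k^\#(I-U_j^\#)\|\lesssim2^{-\beta(j-k+1)},\qquad\|U_{p,k}^\#(I-U_{p,j}^\#)\|\lesssim p^{-\beta(j-k+1)},
\]
with constants independent of $P$, $p$ and $N$.

Lemma \ref{pos} therefore applies to all these sequences, with $\lambda=2^{-\beta}$ or $\lambda=p^{-\beta}$, and with the same $s$. Put $z_0=\beta s$ and $\tau=2^{-z_0}$; these constants depend only on the model. For $\re z>0$ let
\[
H=(1-\tau)\sum_{k<L}\tau^kU_k+\tau^LI,\qquad H_p(z)=(1-p^{-z})\sum_{k\geq0}p^{-kz}U_{p,k}.
\]
The lemma gives
\begin{equation}\label{fact}
\begin{aligned}
H&=F^\ast(I+V)F,&\|V\|&\leq1/10,\\
H_p(z_0)&=F_p^\ast(I+V_p)F_p,\qquad&\|V_p\|&\leq p^{-\beta/8}/10,
\end{aligned}
\end{equation}
where each operator lies in the von Neumann algebra generated by the corresponding factor of \eqref{factors}.

Let $E_p$ be the projection on the $\Gamma_{M_p}$-invariant vectors. It commutes with $\tp$, and $H_p(z)=I$ on its range. If $P_0$ is large enough, then by Lemma \ref{local}(c)
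\begin{equation}\label{half}
\|H_p(z)(I-E_p)\|\leq2\Big(Cp^{-\beta}+\sum_{k\geq1}p^{-kz_0/2}\Big)\leq\frac12\qquad(\re z\geq z_0/2).
\end{equation}
We define $\mathcal H(z)=H\prod_{p\in\mathcal P}H_p(z)$ and
\[
Z(z)=\tfrac12\big(\langle\mathcal H(z)\tv,\tv\rangle+\overline{\langle\mathcal H(\overline z)\tv,\tv\rangle}\big).
\]
The function $Z$ is holomorphic in $\re z>0$, and $Z(z_0)=\re\langle\mathcal H(z_0)\tv,\tv\rangle$. We estimate this number from both sides.

\begin{lemma}\label{upper}
There is $c>0$, independent of $P$, such that
\[
|Z(z_0)|\lesssim(\eta+N^{-\beta\eps}+\tau^L)^c.
\]
\end{lemma}

\begin{proof}
By \eqref{half}, $|Z(z)|\leq3$ for $\re z\geq z_0/2$. Now let $\re z=2$. If $q=\prod_{p\in\mathcal P}p^{k_p}$ and $k<L$, the Chinese remainder theorem gives
\[
U_k\prod_{p\in\mathcal P}U_{p,k_p}=\tp(\mu_{2^{-k}N}\otimes\sigma_{qW^k,M}).
\]
Denote this operator by $T_{q,k}$. Summing over all such $q$, we get
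\[
Z(z)=\prod_{p\in\mathcal P}(1-p^{-z})\sum_qq^{-z}\Big[(1-\tau)\sum_{k<L}\tau^k\re\langle T_{q,k}\tv,\tv\rangle+O(\tau^L)\Big].
\]
The product is $O(1)$, and the terms with $q>N^{\eps/2}$ contribute $O(N^{-\eps/2})$. For the other terms we have $qW^k\leq N^\eps$ and $2^{-k}N\geq N^{1-\eps}$, so \eqref{prod1} gives $|\re\langle T_{q,k}\tv,\tv\rangle|\lesssim\eta+N^{-\beta\eps}$. Thus $|Z(z)|\lesssim\eta+N^{-\beta\eps}+\tau^L$ on the line $\re z=2$. The lemma follows from the three lines theorem in the strip $z_0/2\leq\re z\leq2$.
\end{proof}

\begin{lemma}\label{below}
We have $Z(z_0)\geq\|v_0\|^2-3\cdot2^{-P^{\beta/8}}$. If $g$ is odd, then $Z(z_0)\geq\|v_0\|^2$.
\end{lemma}

\begin{proof}
The operator $\mathcal H(z_0)$ fixes the invariant vectors and preserves their orthogonal complement. With $u=\tv-\tv_0$ we therefore have
\[
Z(z_0)\geq\|v_0\|^2+\re\langle\mathcal H(z_0)u,u\rangle.
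\]

If $g$ is odd, the substitution $n\mapsto-n$ shows that each $U_{p,k}$ is self-adjoint. By \eqref{fact}, $H+H^\ast$ and the $H_p(z_0)$ are then commuting positive operators. Their product $\mathcal H(z_0)+\mathcal H(z_0)^\ast$ is positive, as required.

In general, decompose $u$ orthogonally as $\sum_{\mathcal S\subseteq\mathcal P}u_{\mathcal S}$, where
\[
u_{\mathcal S}=\prod_{p\in\mathcal S}(I-E_p)\prod_{p\in\mathcal P\setminus\mathcal S}E_p\,u.
\]
These projections commute with $\mathcal H(z_0)$, so there are no cross terms. Put $u'_{\mathcal S}=F\prod_{p\in\mathcal S}F_p\,u_{\mathcal S}$. By \eqref{fact},
\[
\langle\mathcal H(z_0)u_{\mathcal S},u_{\mathcal S}\rangle=\Big\langle(I+V)\prod_{p\in\mathcal S}(I+V_p)u'_{\mathcal S},u'_{\mathcal S}\Big\rangle.
\]
If $|\mathcal S|\leq P^{\beta/8}$, the operator on the right is within $e^{1/5}-1<1$ of the identity, so the real part is nonnegative. If $|\mathcal S|>P^{\beta/8}$, the left side has modulus at most $2^{-P^{\beta/8}}\|u_{\mathcal S}\|^2$ by \eqref{half}. Summing over $\mathcal S$ proves the lemma.
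\end{proof}

We now choose $P$. If $g$ is odd, take $P=P_0$. Then $L\gtrsim\log N$, and the two lemmas give $\|v_0\|^2\lesssim\eta^c+N^{-c'}$. In general take $P=(\log N)^{1/2}$. Since $W\leq4^P$, we have $L\gtrsim(\log N)^{1/2}$, and
\[
\|v_0\|^2\lesssim\eta^c+\exp\big(-c'(\log N)^{1/2}\big)+2^{-(\log N)^{\beta/16}}.
\]
This proves Theorem \ref{Main2}.\qed

\section{Exponential sums in arbitrary step}\label{oscil}

With $D$ as in \eqref{D}, define
\begin{gather*}
S_N(\theta)=N^{-2r}\sum_{\n\in\{1,\ldots,N\}^{2r}}\e(\theta\cdot D(\n)),\qquad S(a/q)=S_q(a/q),\\
J(\xi)=\int_{[0,1]^{2r}}\e(\xi\cdot D(\n))\,d\n.
\end{gather*}
Let $\mathfrak M_N\subseteq(\R/\Z)^m$ be the set of points $a/q+N^{-1}\circ\xi$ with $a\in\Z^m$, $1\le q\leq N^{\eps_0}$ and $|\xi|\leq N^{\eps_0}$, where $\eps_0=1/(4m+8)$. In this section implied constants may also depend on $r$.

\begin{proposition}\label{minarcs}
The following hold for every sufficiently large $r$.

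(i) $|S_N(\theta)|\lesssim N^{-\Theta-1}$ for $\theta\notin\mathfrak M_N$.

(ii) $S_N(a/q+N^{-1}\circ\xi)=S(a/q)J(\xi)+O(q(1+|\xi|)/N)$.

(iii) $|S(a/q)|\lesssim q^{-m-2}$ if $a/q$ has exact denominator $q$, and $|J(\xi)|\lesssim(1+|\xi|)^{-m-2}$.
\end{proposition}

We start with a familiar consequence of the fact that the $X_j$ generate $\g$; compare \cite{CNSW}. Let $\omega_i=D^{-1}\partial_iD:\R^{2r}\to\g$ be the logarithmic derivatives of $D$.

\begin{lemma}\label{span}
There is $r_0$ such that, for $r=r_0$, the values of the $\omega_i$ span $\g$.
\end{lemma}

\begin{proof}
Since $g(0)=1$, the span increases with $r$. Let $\mathfrak v$ be its eventual value. Multiplying $D$ on the right by $g(0)^{-1}g(t)$ replaces $\omega_i$ by $\mathrm{Ad}(g(t))^{-1}\omega_i$. So $\mathfrak v$ is invariant under this unipotent map, hence under its logarithm $-\sum_jt^j\,\mathrm{ad}X_j$, hence under each $\mathrm{ad}X_j$. Thus $\mathfrak v$ is an ideal. It contains $g(t)^{-1}g'(t)$, which equals $\sum_j jt^{j-1}X_j$ modulo $[\g,\g]$. Therefore $\mathfrak v+[\g,\g]=\g$, and $\mathfrak v=\g$ by nilpotency.
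\end{proof}

Let $\g_w$ be the part of $\g$ of weight $w$. Call $\theta\in\g_w$ \emph{$H$-major} if $|\theta-a/q|\leq HN^{-w}$ for some integer vector $a$ and some $1\leq q\leq H$. Let $\Gamma^{[w]}$ be the quotient of $\Gamma$ obtained by discarding the coordinates of weight greater than $w$. An element $y$ of weight $w$ is central in $\Gamma^{[w]}$, and $xy=x+y$ there. For real $\alpha$, let $\|\alpha\|$ be the distance from $\alpha$ to $\Z$.

\begin{lemma}\label{central}
There is $c_0>0$, depending only on the model, with the following property. Let $0<\eps<1/2$, and suppose that $\theta\in\g_w$ is not $N^\eps$-major. Let $\rho$ be a unitary representation of $\Gamma^{[w]}$ in which each $y$ of weight $w$ acts by the scalar $\e(\theta\cdot y)$. Then, for every arithmetic progression $\mathcal I\subseteq\{1,\ldots,N\}$,
\[
\Big\|\sum_{n\in\mathcal I}\rho(g(n))\Big\|\lesssim_\eps N^{1-c_0\eps}.
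\]
\end{lemma}

\begin{proof}
Suppose that $N$ is large and that the norm is at least $\delta N$, where $\delta=N^{-c_0\eps}$. Then the common difference $b$ of $\mathcal I$ is at most $2/\delta$. In this proof we take $r=r_0$ in \eqref{D} and put $k=2r_0$. Since $\|(T^\ast T)^{r_0}\|=\|T\|^k$ for any operator $T$,
\begin{equation}\label{large}
\Big\|N^{-k}\sum_{\n\in\mathcal I^k}\rho(D(\n))\Big\|\geq\delta^k.
\end{equation}

{\bf Step 1.} Fix $\mathbf i=(i_1,\ldots,i_w)\in\{1,\ldots,k\}^w$, and let $\mathbf u_1,\ldots,\mathbf u_k$ be the standard basis of $\Z^k$. Define $D_0=D$ and
\[
D_j(\n)=D_{j-1}(\n)^{-1}D_{j-1}(\n+h_j\mathbf u_{i_j}),
\]
so that $D_j$ also depends on $h_1,\ldots,h_j$. The component $D_w^{(u)}$ is a homogeneous polynomial of degree $u$ in $(\n,h_1,\ldots,h_w)$, and it vanishes whenever some $h_j$ does. Hence, in $\Gamma^{[w]}$,
\begin{equation}\label{top}
D_w(\n)=h_1\cdots h_wZ_{\mathbf i}
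\end{equation}
for a constant integer vector $Z_{\mathbf i}\in\g_w$.

As a polynomial in $h_1$, we have $D_1=h_1\omega_{i_1}+O(h_1^2)$. In the later steps all commutator terms are divisible by $h_1^2$, so the coefficient of $h_1$ undergoes ordinary differencing. Since $\omega_{i_1}^{(w)}$ is homogeneous of degree $w-1$, it follows that
\[
Z_{\mathbf i}=\partial_{i_w}\cdots\partial_{i_2}\omega_{i_1}^{(w)}.
\]
By Lemma \ref{span}, the vectors $Z_{\mathbf i}$ span $\g_w$.
\medskip

{\bf Step 2.} Let $\mathcal B\subseteq\{1,\ldots,N\}^k$ be a product of progressions of difference $b$, and let $F$ be an operator valued function. The Cauchy--Schwarz inequality in the variables other than $n_i$ gives
\[
\Big\|\frac1{N^k}\sum_{\n\in\mathcal B}F(\n)\Big\|^2\leq\frac1N\sum_{|h|<N,\ b\mid h}\Big\|\frac1{N^k}\sum_{\n\in\mathcal B\cap(\mathcal B-h\mathbf u_i)}F(\n)^\ast F(\n+h\mathbf u_i)\Big\|.
\]
Apply this to \eqref{large} successively in the directions $i_1,\ldots,i_{w-1}$. The summand becomes $\rho(D_{w-1}(\n))$. Put $\alpha=b\,\theta\cdot Z_{\mathbf i}$. By \eqref{top}, adding $b$ to $n_{i_w}$ multiplies the summand by $\e(h_1\cdots h_{w-1}\alpha)$. Summing the geometric series, we obtain
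\[
\delta^{C}N^w\lesssim\sum_{|h_1|,\ldots,|h_{w-1}|<N}\min\big(N,\|h_1\cdots h_{w-1}\alpha\|^{-1}\big),\qquad C=k2^{\ell}.
\]

This is the sum that occurs in the classical Weyl inequality. If $(a,q)=1$, $q\leq N^w$ and $|\alpha-a/q|\leq q^{-2}$, it is at most $N^{w+o(1)}(q^{-1}+N^{-1}+qN^{-w})$. For $w\geq2$ this follows from the divisor bound and \cite[Lemma 2.2]{Va}, and for $w=1$ it is immediate. By Dirichlet's theorem we can choose $a/q$ with $q\leq\delta^{C+2}N^w$ and $|q\alpha-a|\leq\delta^{-C-2}N^{-w}$. If $c_0\leq1/(C+2)$, we conclude that $\delta^{C+1}\lesssim q^{-1}+\delta^{C+2}$, so $q\lesssim\delta^{-C-1}$.

Thus for each $\mathbf i$ there is a positive integer $q_{\mathbf i}=bq\lesssim\delta^{-C-2}$ with $\|q_{\mathbf i}\,\theta\cdot Z_{\mathbf i}\|\leq\delta^{-C-2}N^{-w}$. A fixed nonzero multiple of each basis vector of $\g_w$ is an integer combination of the $Z_{\mathbf i}$. Multiplying the denominators, we find that $\theta$ is $\delta^{-C'}$-major, where $C'$ depends only on the model. This is a contradiction if $c_0<1/C'$.
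\end{proof}

\begin{proof}[Proof of Proposition \ref{minarcs}]
(i) Let $\eps_w=\eps_0C_0^{-w}$, where $C_0=\max(2,6/c_0)$, so that $\sum_{w\geq1}\eps_w\leq\eps_0$. If every $\theta^{(w)}$ were $N^{\eps_w}$-major, $\theta$ would lie in $\mathfrak M_N$. Let $w$ be the largest weight for which $\theta^{(w)}$ is not $N^{\eps_w}$-major. For $u>w$ we can write $\theta^{(u)}=a^{(u)}/q+\vartheta^{(u)}$, with a common denominator $q\leq N^{2\eps_{w+1}}$ and with $|\vartheta^{(u)}|\leq N^{\eps_{w+1}-u}$.

Split $\n$ into $q^{2r}$ classes modulo $q$. On each class the factor of $\e(\theta\cdot D)$ coming from the $a^{(u)}/q$ is constant. The factor $\phi=\e(\sum_{u>w}\vartheta^{(u)}\cdot D^{(u)})$ satisfies $|\partial^\sigma\phi|\lesssim N^{(\eps_{w+1}-1)|\sigma|}$ on $[1,N]^{2r}$ for $\sigma\in\{0,1\}^{2r}$, where $|\sigma|$ is the order of the derivative. Partial summation removes it at the cost of a factor $N^{2r\eps_{w+1}}$. Hence
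\begin{equation}\label{reduce}
|S_N(\theta)|\lesssim N^{6r\eps_{w+1}-2r}\sup\Big|\sum_{\n\in\mathcal I_1\times\cdots\times\mathcal I_{2r}}\e\Big(\sum_{u\leq w}\theta^{(u)}\cdot D^{(u)}(\n)\Big)\Big|,
\end{equation}
where the supremum is over progressions $\mathcal I_i\subseteq\{1,\ldots,N\}$.

Consider the Hilbert space of functions $f$ on $\Gamma^{[w]}$ that satisfy $f(xy)=\e(\theta^{(w)}\cdot y)f(x)$ for $y$ of weight $w$ and are square summable over $\Gamma^{[w-1]}$. Lemma \ref{central} applies to the representation $\rho(\gamma)f(x)=f(x\gamma)$. So the operators $T_i=\sum_{n\in\mathcal I_i}\rho(g(n))$ have norm $O(N^{1-c_0\eps_w})$.

Let $f_0(x)=\e(\sum_{u\leq w}\theta^{(u)}\cdot x^{(u)})$ if $|x^{(u)}|\leq C_rN^u$ for all $u<w$, and let $f_0(x)=0$ otherwise. This function lies in our space and has norm $O(N^{\Theta/2})$. If $C_r$ is large, the sum in \eqref{reduce} is the value of $T_1^\ast T_2\cdots T_{2r-1}^\ast T_{2r}f_0$ at the identity. Therefore
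\[
|S_N(\theta)|\lesssim N^{6r\eps_{w+1}-2rc_0\eps_w+\Theta/2}\leq N^{\Theta/2-rc_0\eps_\ell},
\]
which proves (i) for large $r$.

(ii) Split $\n$ into classes modulo $q$. By homogeneity, the sum over each class is a multiple of a Riemann sum, with mesh $q/N$, for the function $\e(\xi\cdot D)$ on $[0,1]^{2r}$. This function has gradient $O(|\xi|)$, and (ii) follows.

(iii) We may assume that $q$ and $|\xi|$ are large. Take $N=q^{2m+4}$, so that $N^{\eps_0}=q^{1/2}$. The point $a/q$ is at distance at least $q^{-3/2}$ from every fraction with denominator at most $q^{1/2}$, so $a/q\notin\mathfrak M_N$. By (i) and (ii), $|S(a/q)|\lesssim q/N$.

Next take $N=\lfloor|\xi|^{2m+4}\rfloor$. The point $N^{-1}\circ\xi$ is too close to $0$ to lie in an arc about a nonzero fraction, and it is outside the arc about $0$ because $|\xi|>N^{\eps_0}$. By (i) and (ii), $|J(\xi)|\lesssim|\xi|/N$.
\end{proof}

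\section{An almost positivity lemma}\label{orthog}

If $U_0\leq U_1\leq\cdots$ are orthogonal projections, any average of them is positive. The following lemma is a perturbation of this fact. Its error is relative rather than additive, and this is what allowed us to multiply many Euler factors in section \ref{proofthm}.

\begin{lemma}\label{pos}
Given $C_1\geq1$ and $\lambda_0\in(0,1)$, there is $s\in(0,1/8]$ with the following property. Let $0<\lambda\leq\lambda_0$, and let $U_0,\ldots,U_L$ be contractions on a Hilbert space with $U_L=I$ and
\[
\|U_k^\#(I-U_j^\#)\|\leq C_1\lambda^{j-k+1}\qquad(0\leq k\leq j\leq L).
\]
Let $\tau=\lambda^s$ and $H=(1-\tau)\sum_{k<L}\tau^kU_k+\tau^LI$. Then
\[
H=F^\ast(I+V)F,\qquad\|V\|\leq\lambda^{1/8}/10,
\]
where $F$ and $V$ lie in the $C^\ast$-algebra generated by the $U_k$.
\end{lemma}

\begin{proof}
Implied constants in this proof depend only on $C_1$ and $\lambda_0$. Put $U_{-1}=0$ and $\Delta_k=U_k-U_{k-1}$ for $0\leq k\leq L$, and let $\Delta_k=0$ for all other $k$. Then
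\[
\sum_k\Delta_k=I,\qquad H=\sum_k\tau^k\Delta_k.
\]
Writing $\Delta_j=(I-U_{j-1})-(I-U_j)$ for $j>k$, and taking adjoints for $j<k$, we get
\begin{equation}\label{ao}
\|\Delta_k^\#\Delta_j^\#\|\leq4C_1\lambda^{|j-k|}.
\end{equation}

Let $R_\pm=\sum_k\tau^{\pm k/2}\Delta_k$. Expanding the products and using $\sum\Delta_k=I$, we find
\begin{align*}
R_-^\ast HR_--I&=\sum_{a,b\in\Z}(\tau^{-(a+b)/2}-1)\sum_j\Delta_{j+a}^\ast\Delta_j\Delta_{j+b},\\
R_-R_+-I&=\sum_{a\in\Z}(\tau^{-a/2}-1)\sum_j\Delta_{j+a}\Delta_j.
\end{align*}
Fix $a,b$, and let $n=|a|+|b|$ and $B_j=\Delta_{j+a}^\ast\Delta_j\Delta_{j+b}$. By \eqref{ao},
\[
\|B_j^\ast B_{j'}\|+\|B_jB_{j'}^\ast\|\lesssim\min(\lambda^n,\lambda^{|j-j'|})\leq\lambda^{(n+|j-j'|)/2}.
\]
The Cotlar--Stein lemma gives $\|\sum_jB_j\|\lesssim\lambda^{n/4}$. The coefficient of this sum vanishes when $n=0$, and for $s\leq1/8$ its modulus is at most $\lambda^{-sn/2}-1\leq8s\lambda^{-n/8}$. The second expansion is estimated in the same way. Hence
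\[
\|R_-^\ast HR_--I\|+\|R_-R_+-I\|\lesssim s\sum_{n\geq1}n\lambda^{n/8}\lesssim s\lambda^{1/8}.
\]

Choose $s$ so that the left side is at most $\lambda^{1/8}/10$. Then $R_-R_+$ is invertible, and $F=R_+(R_-R_+)^{-1}$ satisfies $R_-F=I$. With $V=R_-^\ast HR_--I$ we obtain $F^\ast(I+V)F=H$.
\end{proof}

\section{A lower bound for the squares}\label{example}

\begin{proof}[Proof of Proposition \ref{lower}]
Let $P=3\log N$, and let $\mathcal P$ be the set of primes $p\leq P$ with $p\equiv3\pmod4$. By the prime number theorem for progressions, their product exceeds $N$ when $N$ is large. Put $a=1/(2\sqrt P)$ and
\[
f(u)=1-\Big(1+\frac1P\Big)\Big(\frac{1-u}2\Big)^a,\qquad|u|\leq1.
\]
This function is holomorphic in the open unit disc and continuous on the closed disc. Since $|\arg(1-f)|\leq\pi a/2\leq\arctan P^{-1/2}$, we have
\begin{equation}\label{sector}
\re f\geq-1/P,\qquad\sqrt P\,|\im f|\leq1-\re f.
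\end{equation}
Moreover $f$ vanishes at $u_0=1-2(1+1/P)^{-1/a}$, and $1-|u_0|\gtrsim P^{-1/2}$.

For $p\in\mathcal P$ and $x\in\Z$, let $\phi_{p,u}(x)=1$ if $p\mid x$, and otherwise let
\[
\phi_{p,u}(x)=\re f(u)+i\Big(\frac xp\Big)\im f(u).
\]
By Gauss's evaluation of quadratic sums, the Fourier coefficients of $\phi_{p,u}$ are $(1+(p-1)\re f(u))/p$ at frequency zero and $(1-\re f(u)\pm\sqrt p\im f(u))/p$ elsewhere. They are nonnegative by \eqref{sector}. Let $\omega$ be the Poisson measure of $u_0$ on the unit circle. Then
\[
\phi(x)=\int\prod_{p\in\mathcal P}\phi_{p,u}(x)\,d\omega(u)
\]
is periodic and positive definite, with $\phi(0)=1$. So $\phi(x)=\langle\pi(x)v,v\rangle$ for a unit vector $v$ in a unitary representation of $\Z$, and $\|v_0\|^2$ is the mean value of $\phi$.

If $1\leq n\leq N$, the number $j$ of primes in $\mathcal P$ that do not divide $n$ is at least $1$. Hence
\[
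\phi(n^2)=\int f(u)^j\,d\omega(u)=f(u_0)^j=0.
\]
On the other hand,
\[
\|v_0\|^2=\int\prod_{p\in\mathcal P}\frac{1+(p-1)\re f(u)}p\,d\omega(u).
\]
The integrand is nonnegative. On the arc $|1-u|\leq P^{-1/a}$ we have $|1-f(u)|\leq2/P$, so the integrand is at least $(1-2/P)^P\gtrsim1$ there. The density of $\omega$ is at least $(1-|u_0|)/2$. Therefore $\|v_0\|^2\gtrsim P^{-1/2-2\sqrt P}$, which is the stated bound.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AAC} C. F. E. Adajar, R. Agrawal, M. R. Choudhuri, C. Y. Chuah, S. Fan, S. Hegde, A. Lott, K. Nandakumar and N. R. Ponagandla, Extensions of the Furstenberg--S\'ark\"ozy theorem via the arithmetic level-$d$ inequality, arXiv:2605.16216.

\bibitem{Ba} H. Bass, The degree of polynomial growth of finitely generated nilpotent groups, Proc. London Math. Soc. 25 (1972).

\bibitem{BM} T. F. Bloom and J. Maynard, A new upper bound for sets with no square differences, Compos. Math. 158 (2022).

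\bibitem{CNSW} M. Christ, A. Nagel, E. M. Stein and S. Wainger, Singular and maximal Radon transforms: analysis and geometry, Ann. of Math. 150 (1999).

\bibitem{CG} L. Corwin and F. P. Greenleaf, Representations of Nilpotent Lie Groups and Their Applications, Part I, Cambridge University Press, 1990.

\bibitem{Fu} H. Furstenberg, Ergodic behavior of diagonal measures and a theorem of Szemer\'edi on arithmetic progressions, J. Analyse Math. 31 (1977).

\bibitem{Gr} B. Green, On S\'ark\"ozy's theorem for shifted primes, J. Amer. Math. Soc. 37 (2024).

\bibitem{GS} B. Green and M. Sawhney, New bounds for the Furstenberg--S\'ark\"ozy theorem, arXiv:2411.17448.

\bibitem{IMMS1} A. D. Ionescu, \'A. Magyar, M. Mirek and T. Z. Szarek, Polynomial averages and pointwise ergodic theorems on nilpotent groups, Invent. Math. 231 (2023).

\bibitem{IMMS2} A. D. Ionescu, \'A. Magyar, M. Mirek and T. Z. Szarek, Polynomial sequences in discrete nilpotent groups of step 2, Adv. Nonlinear Stud. 23 (2023).

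\bibitem{IMW} A. D. Ionescu, \'A. Magyar and S. Wainger, Averages along polynomial sequences in discrete nilpotent Lie groups: singular Radon transforms, in Advances in Analysis: The Legacy of Elias M. Stein, Princeton University Press, 2014.

\bibitem{KM} T. Kamae and M. Mend\`es France, Van der Corput's difference theorem, Israel J. Math. 31 (1978).

\bibitem{KKS} A. Koutsogiannis, B. Kuca and W. Sun, Structure of 2-step nilpotent ergodic averages for distinct-degree polynomials, arXiv:2607.29368.

\bibitem{Le} A. Leibman, Multiple recurrence theorem for measure preserving actions of a nilpotent group, Geom. Funct. Anal. 8 (1998).

\bibitem{LM} N. Lyall and \'A. Magyar, Polynomial configurations in difference sets, J. Number Theory 129 (2009).

\bibitem{MR} M. Matolcsi and I. Z. Ruzsa, Difference sets and positive exponential sums II: cubic residues modulo $m$, Proc. Steklov Inst. Math. 314 (2021).

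\bibitem{Mo} H. L. Montgomery, Ten Lectures on the Interface between Analytic Number Theory and Harmonic Analysis, Amer. Math. Soc., 1994.

\bibitem{NS} M. Nin\v cevi\'c and S. Slijep\v cevi\'c, Positive exponential sums and odd polynomials, Rad Hrvat. Akad. Znan. Umjet. Mat. Znan. 18 (2014).

\bibitem{Sa} A. S\'ark\"ozy, On difference sets of sequences of integers I, Acta Math. Acad. Sci. Hungar. 31 (1978).

\bibitem{Sl} S. Slijep\v cevi\'c, On van der Corput property of squares, Glas. Mat. Ser. III 45 (2010).

\bibitem{Ta} T. Tao, The Ionescu--Wainger multiplier theorem and the adeles, Mathematika 67 (2021).

\bibitem{Va} R. C. Vaughan, The Hardy--Littlewood Method, second edition, Cambridge University Press, 1997.

\end{thebibliography}

\end{document}
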